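# Bilinear forms with Kloosterman fractions of arbitrary degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ and $G$ be integral binary forms without a common factor. We prove a power saving for bilinear forms in $e(h\overline{F(m,n)}/G(m,n))$, with arbitrary coefficients and with $m,n$ of the same size. This extends the balanced case of the theorem of Duke, Friedlander and Iwaniec on $\overline m/n$ to all degrees. In particular it covers the fractions $\overline m^{\,2}/n^2$ that arise from Pell's equation, and it shows that $\overline p^{\,a}/q^b$ is equidistributed over pairs of primes. The proof writes each fraction as a character of a torus on which $\mathrm{SL}(2,\mathbb Z)$ acts, and uses a large values estimate for exponential sums over orbits.

## 1. Introduction

**1.1.** Let $F,G\in\mathbb Z[X,Y]$ be binary forms of degrees $a,b\ge1$ with no common nonconstant factor. We call $(F,G)$ a *coprime pair* of degree $d=a+b$. Its *height* is the largest absolute value of a coefficient.

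A point $v\in\mathbb Z^2$ is *admissible* if $G(v)\neq0$ and $\gcd(F(v),G(v))=1$. For such $v$ the equation
$$rF(v)+sG(v)=1$$
is soluble in integers, and $r/G(v)$ is well defined modulo one. This is the Kloosterman fraction $\overline{F(v)}/G(v)$. With $e(z)=\mathrm e^{2\pi iz}$ and an integer $h\ne0$, put
$$\psi(v)=\psi_{F,G,h}(v)=e\Big(h\,\frac{\overline{F(v)}}{G(v)}\Big)$$
for admissible $v$, and $\psi(v)=0$ otherwise. We are concerned with the sums
$$\mathcal B(\alpha,\beta)=\sum_{1\le m,n\le U}\alpha_m\beta_n\,\psi(m,n).$$
The trivial bound is $\|\alpha\|_2\|\beta\|_2\,U$.

**1.2.** For $F=X$, $G=Y$ and fixed $h$, Duke, Friedlander and Iwaniec [6] improved the trivial bound by a factor $U^{-1/48+\varepsilon}$. Bettin and Chandee [1] replaced $1/48$ by $1/20$. Both arguments end with an application of Weil's bound.

**1.3.** In higher degree the modulus $G(m,n)$ has size about $U^b$, while each variable runs only up to $U$. For $b\geq2$, completing the sum and applying Weil's bound gives nothing.

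The borderline example is $\overline m^{\,2}/n^2$. It occurs in Fouvry's work [9] on Hooley's conjecture [10] about the size of fundamental solutions of Pell's equation. As Bourgain points out in [2], a power saving for the sum over $m$ is available only when its length exceeds $n^{1+\varepsilon}$. We know of no published power saving for this example with $m$ and $n$ of the same size, even when $\alpha=\beta=1$.

We obtain one for all pairs and all coefficients.

**1.4. Theorem.** *For every $d\ge3$ there is $\delta=\delta(d)>0$ with the following property. Let $U\geq 1$, let $(F,G)$ be a coprime pair of degree $d$ and height at most $U^\delta$, and let $0<|h|\le U^\delta$. Then, for all complex sequences $\alpha,\beta$,*
$$\mathcal B(\alpha,\beta)\ll_d\|\alpha\|_2\|\beta\|_2\,U^{1-\delta}.$$

Since the coefficients are arbitrary, the fractions remain equidistributed when $m$ and $n$ are confined to any sets that are not too sparse.

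**1.5. Corollary.** *Let $F,G,U,\delta$ be as in Theorem 1.4, and let $\mathcal A_1,\mathcal A_2\subset[1,U]\cap\mathbb Z$. Let $W$ be the number of admissible points in $\mathcal A_1\times\mathcal A_2$. For any interval $I\subset[0,1]$, the number of these points with $\{\overline{F(v)}/G(v)\}\in I$ is*
$$|I|\,W+O_d(U^{2-\delta}\log 2U).$$

**1.6.** For $F=X^a$ and $G=Y^b$, the fraction locates the least pair of consecutive integers divisible by $n^b$ and $m^a$ respectively. We can therefore count such pairs in a range shorter than the modulus $m^an^b$ by a power.

**1.7. Corollary.** *Let $a,b\geq1$, $a+b\ge3$, and $\delta=\delta(a+b)$. Let $U\geq1$, let $\mathcal A_1,\mathcal A_2\subset(U,2U]\cap\mathbb Z$, and let $T\le U^{a+b}$ be a positive integer. Then*
$$\#\{(t,m,n)\in[1,T]\times\mathcal A_1\times\mathcal A_2:\ m^a\mid t+1,\ n^b\mid t\}
=T\sum_{\substack{m\in\mathcal A_1,\ n\in\mathcal A_2\\ \gcd(m,n)=1}}\frac1{m^an^b}+O_{a,b}(U^{2-\delta/4}).$$

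For instance, suppose $U^{4-\delta/5}\le T\le U^4$. Then the number of triples $(t,p,q)$ with $t\le T$, primes $p,q\in(U,2U]$, $p^2\mid t+1$ and $q^2\mid t$ is asymptotic to $T/(2U\log U)^2$.

**1.8. Remark.** The exponent $\delta(d)$ is effective but very small. The theorem is nontrivial only when the ranges of $m$ and $n$ agree up to a small power of $U$. We do not treat very unequal ranges, and we prove nothing about an individual modulus.

**1.9. A brief review.** The distribution of the least solution of $rm+sn=1$ was studied by Dinaburg and Sinai [5]. For the squares in 1.3, Bourgain [2] obtained a logarithmic saving in very short ranges. Xi [17] obtained power savings for smooth moduli, and Korolev [13] treated short Kloosterman sums to powerful moduli.

The tori we use are the fibres of the homogeneous spaces attached to $\mathrm{SL}(2,\mathbb R)\ltimes\mathrm{Sym}^k(\mathbb R^2)$. The case $k=1$ underlies the work of Elkies and McMullen [8] on $\sqrt n$ modulo one. Browning and Vinogradov [4] made that work effective by means of Weil's bound, following Strömbergsson [16]. Elkies [7] met the case $k=2$ in his study of small values of $|x^3-y^2|$.

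Section 5 adapts an idea of Bourgain, Furman, Lindenstrauss and Mozes [3]: a large Fourier coefficient forces concentration at one scale, and the group action carries this to other scales. Kim [12] used a related strategy for affine lattices. We need none of their theorems. The averaging over sublattices in Section 7 is a Turán–Kubilius argument in the manner of Kátai [11], and it plays the part of the amplifier in [6]. The only deep result we use is Weil's bound for classical Kloosterman sums.

## 2. The plan

**2.1.** Let $V_k$ be the space of real binary forms of degree $k$, and $V_k(\mathbb Z)$ the lattice of integral forms. We write $|P|$ for the largest absolute value of a coefficient of $P$. For a linear functional $\omega$ on $V_k$, we write $|\omega|$ for its largest absolute value on a monomial. We call $\omega$ *integral* if it takes integer values on $V_k(\mathbb Z)$.

Let $(F,G)$ be a coprime pair of degree $d$, and put
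$$k=d-2\ge1.$$
The map $(A,B)\mapsto AF+BG$ from $V_{b-1}\times V_{a-1}$ to $V_{k+1}$ is an isomorphism. Its determinant is $\pm R$, where $R\geq1$ is the absolute value of the resultant. Write
$$P=A_PF+B_PG\qquad(P\in V_{k+1}).$$
For $g\in V_k$, the identity $Y\cdot Xg=X\cdot Yg$ shows that $G$ divides $YA_{Xg}-XA_{Yg}$. Both have degree $b$, so
$$YA_{Xg}-XA_{Yg}=\omega_{F,G}(g)\,G \tag{2.1}$$
for a linear functional $\omega_{F,G}$ on $V_k$. This is the classical residue of $g/FG$.

We first treat sums without coefficients, allowing a product of several fractions.

**2.2. Theorem.** *For $d\ge3$ and $s\ge1$ there is $\delta_2=\delta_2(d,s)\in(0,\frac1{100}]$ with the following property. Let $(F_i,G_i)$, $1\le i\le s$, be coprime pairs of degree $d$ and height at most $U^{\delta_2}$. Let $0<|h_i|\le U^{\delta_2}$, and suppose that*
$$\sum_{i=1}^s h_i\,\omega_{F_i,G_i}\neq0 .$$
*Then, for every convex set $\mathcal D\subset[-U,U]^2$,*
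$$\sum_{v\in\mathcal D\cap\mathbb Z^2}\ \prod_{i=1}^s\psi_{F_i,G_i,h_i}(v)\ll_{d,s}U^{2-\delta_2}.$$

**2.3.** In Section 3 we attach to each primitive vector $v$ a form $\xi(v)\in V_k$ that does not depend on $F$ or $G$. It has three properties.

- Up to a congruence term and a small error, $\overline{F(v)}/G(v)$ equals $\omega_{F,G}(\xi(v))$.
- If $\gamma\in \mathrm{SL}(2,\mathbb Z)$ is small compared with $v$, then $\xi(\gamma v)$ is very close to $\gamma\xi(v)$.
- Modulo $V_k(\mathbb Z)$, the points $\xi(v)$ do not concentrate in any small ball.

Euclid's algorithm writes almost every primitive vector uniquely as $\gamma v$, with $\gamma$ of a prescribed size $L$ (Section 4). The sum over $\gamma$ is then an exponential sum over an orbit, evaluated at $\xi(v)$. The main estimate says that such a sum can be large only on $L^\varepsilon$ balls of radius $L^{-k}$ (Section 5). Few of the points $\xi(v)$ lie in these balls, and Theorem 2.2 follows (Section 6).

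To remove $\alpha$ and $\beta$, we average over sublattices of prime index and apply the Cauchy–Schwarz inequality to the two rows of a basis matrix. This leaves a product of four fractions, to which Theorem 2.2 applies (Section 7).

Implied constants depend only on $d$, and on $s$ and $\varepsilon$ where these occur. All our estimates are trivial when $U$ or $L$ is bounded, so we take these parameters to be large.

## 3. Bézout forms

**3.1.** Let $\mathcal P$ be the set of column vectors $v=(x,y)$ with coprime positive integer entries, and put $|v|=x+y$. Let $\mathcal M$ be the monoid of matrices in $\mathrm{SL}(2,\mathbb Z)$ with nonnegative entries. It is freely generated by
$$\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
Denote by $u(\gamma)$ the vector of row sums of $\gamma$, by $w(\gamma)$ the vector of column sums, and by $\|\gamma\|$ the sum of all entries. By Euclid's algorithm, $u$ and $w$ are bijections $\mathcal M\to\mathcal P$. Moreover
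$$\|\gamma'\gamma''\|=w(\gamma')\cdot u(\gamma''). \tag{3.1}$$
The set $\mathcal M_L=\{\gamma\in\mathcal M:\|\gamma\|\le L\}$ has at most $L^2$ elements.

For $v\in\mathcal P$, let $\gamma_v\in\mathcal M$ be the matrix with $u(\gamma_v)=v$. Then $\|\gamma_v\|=|v|$, and $\gamma_{\gamma v}=\gamma\gamma_v$ for $\gamma\in\mathcal M$.

**3.2.** The group $\mathrm{SL}(2,\mathbb Z)$ acts on forms by $\gamma P=P\circ\gamma^{-1}$. It therefore acts on the torus $\mathbb T=V_k/V_k(\mathbb Z)$, which we give the metric induced by $|\cdot|$. For $\gamma\in\mathcal M$, both $\gamma$ and $\gamma^{-1}$ have Lipschitz constant $O(\|\gamma\|^k)$ on $V_k$ and on $\mathbb T$.

For $v=(x,y)\in\mathcal P$ put
$$\lambda_v=yX-xY,\qquad \ell_v=\gamma_vX,\qquad P_v=\Big(\frac{X+Y}{|v|}\Big)^{k+1}.$$
The linear form $\ell_v$ is integral, and $\ell_v(v)=P_v(v)=1$. So there is a unique $\xi(v)\in V_k$ with
$$\ell_v^{\,k+1}=P_v+\lambda_v\,\xi(v). \tag{3.2}$$
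We call $\xi(v)$ the *Bézout form* of $v$.

**3.3. Lemma.** *For $\gamma\in\mathcal M$ and $v\in\mathcal P$,*
$$|\xi(\gamma v)-\gamma\xi(v)|\ll(\|\gamma\|/|v|)^{k+1}.$$

*Proof.* We have $\ell_{\gamma v}=\gamma\ell_v$ and $\lambda_{\gamma v}=\gamma\lambda_v$. Hence
$$\lambda_{\gamma v}\,\big(\xi(\gamma v)-\gamma\xi(v)\big)=\gamma P_v-P_{\gamma v}.$$
The right side has norm $O((\|\gamma\|/|v|)^{k+1})$. The lemma follows because $|\lambda g|\gg|\lambda||g|$ for $\lambda\in V_1$ and $g\in V_k$, and $|\lambda_{\gamma v}|\ge1$. ∎

**3.4. Lemma.** *Let $(F,G)$ be a coprime pair of degree $d$ and height at most $H$, and put $\omega=\omega_{F,G}$.*

(i) *We have $\omega\ne0$ and $|\omega|\ll H^d$. There is a positive multiple $Q\ll H^{d+1}$ of $R$ such that $Q\omega$ is integral.*

(ii) *For an integer matrix $\gamma$ with $\det\gamma\neq0$,*
$$\omega_{F\circ\gamma,\,G\circ\gamma}(g)=\frac{\omega(g\circ\gamma^{-1})}{\det\gamma}.$$

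*Proof.* Define $\lambda_v=yX-xY$ for all $v=(x,y)\in\mathbb C^2$, and extend everything linearly to complex forms. Evaluating (2.1) at $v$ gives
$$A_{\lambda_vg}(v)=\omega(g)\,G(v). \tag{3.3}$$
Let $v\neq0$ be a complex zero of $F$, so that $G(v)\ne0$. Choose $A\in V_{b-1}$ with $A(v)\ne0$. Then $AF=\lambda_vg$ for some complex form $g$, and (3.3) gives $\omega(g)\ne0$.

By Cramer's rule, $R\ll H^d$ and $|A_P|\ll H^d|P|$, and the forms $RA_P$, $RB_P$ are integral when $P$ is. So (i) follows from (2.1) with $Q=R|c|$, where $c$ is a nonzero coefficient of $G$.

For (ii), compose the decomposition of $\lambda_{\gamma v}g$ with $\gamma$. Since $\lambda_{\gamma v}\circ\gamma=(\det\gamma)\lambda_v$, formula (3.3) for the two pairs gives
$$(\det\gamma)\,\omega_{F\circ\gamma,G\circ\gamma}(g\circ\gamma)\,G(\gamma v)=\omega(g)\,G(\gamma v)$$
for all $v$. ∎

**3.5. Lemma.** *With the same notation, there is a function $\chi$ on $\mathrm{SL}(2,\mathbb Z/R\mathbb Z)$, with $|\chi|\le1$, such that*
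$$\psi_{F,G,h}(v)=\chi(\gamma_v)\,e\big(h\,\omega(\xi(v))\big)+O\big(|h|H^d/|v|\big)$$
*for all $v\in\mathcal P$ with $G(v)\ne0$.*

*Proof.* Write $\ell_v^{k+1}=AF+BG$. Then
$$A(v)F(v)+B(v)G(v)=1,$$
and $RA(v)$, $RB(v)$ are integers whose residues modulo $R$ depend only on $\gamma_v$ modulo $R$. In particular $\gcd(F(v),G(v))$ divides $R$. So admissibility also depends only on $\gamma_v$ modulo $R$. We set $\chi=0$ on the classes that are not admissible.

Let $v$ be admissible and let $rF(v)+sG(v)=1$. Subtracting the two equations shows that
$$Rr=RA(v)+jG(v),\qquad Rs=RB(v)-jF(v)$$
for an integer $j$. As $F(v)$ and $G(v)$ are coprime, these relations read modulo $R$ determine $j$ modulo $R$. Thus $j$ modulo $R$ is a function of $\gamma_v$ modulo $R$. By (3.2) and (3.3),
$$\frac r{G(v)}=\frac jR+\frac{A(v)}{G(v)}=\frac jR+\omega(\xi(v))+\frac{A_{P_v}(v)}{G(v)}.$$
Finally $|G(v)|\ge1$ and $A_{P_v}(v)\ll H^d|v|^{-(d-1)}|v|^{b-1}\le H^d/|v|$. Take $\chi(\gamma_v)=e(hj/R)$. ∎

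**3.6. Lemma.** *Let $Q$ be a positive integer and $Z\ge1$. For any ball in $\mathbb T$ of radius $\rho$, the number of $v\in\mathcal P$ with $|v|\le Z$ for which $\xi(v)/Q$ lies in this ball is*
$$O\big(Z^\varepsilon(Q\rho Z^2+Z)\big).$$

*Proof.* Let $v=(x,y)$ and $z=\ell_v(1,0)$. Since $\ell_v(v)=1$, we have $xz\equiv1\pmod y$. Evaluating (3.2) at $(1,0)$ shows that the coefficient of $X^k$ in $\xi(v)$ is
$$\frac{z^{k+1}-|v|^{-k-1}}{y}.$$
For fixed $y$, the condition on $v$ therefore confines $z^{k+1}$ to $O(Q\rho y+1)$ residue classes modulo $y$. A reduced class has $O(y^{\varepsilon/2})$ roots of order $k+1$. Each class of $z$ gives at most $2Z/y$ values of $x$. Summing over $y\le Z$ proves the lemma. ∎

## 4. Factorization

**4.1.** For $M\ge2$ and $K\ge1$ put
$$\mathcal C(M,K)=\{u\in\mathcal P:\ M/K\le u_1,u_2\le M<u_1+u_2\}.$$
This set has at most $M^2$ elements. It describes the Farey dissection of order $M$, with the most unbalanced intervals removed.

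**4.2. Lemma.** *Each $\gamma\in\mathcal M$ has at most one factorization $\gamma=\gamma'\gamma''$ in $\mathcal M$ with $u(\gamma'')\in\mathcal C(M,K)$. All but at most*
$$M^2+2L^2/K$$
*of the elements of $\mathcal M_L$ have such a factorization, and for these $\|\gamma''\|\le2M$ and $\|\gamma'\|\le KL/M$.*

*The same holds with the roles of the factors exchanged, that is, with $w(\gamma')\in\mathcal C(M,K)$, $\|\gamma'\|\le2M$ and $\|\gamma''\|\le KL/M$.*

*Proof.* Multiplication on the left by a generator replaces $u=(u_1,u_2)$ by $(u_1+u_2,u_2)$ or $(u_1,u_1+u_2)$. So the norms of the successive right factors of $\gamma$ increase, and the larger entry of each $u$ is the preceding norm. Consequently, if $\|\gamma\|>M$, exactly one right factor $\gamma''$ has
$$\max(u_1,u_2)\le M<u_1+u_2,\qquad u=u(\gamma''),$$
namely the first one of norm greater than $M$. This proves uniqueness. The bounds on the norms follow from (3.1).

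At most $M^2$ matrices have $\|\gamma\|\le M$. It remains to count those for which $\min(u_1,u_2)<M/K$. Suppose $u_1\le u_2$. Then $u_2>M/2$, and for given $u_1$ there are at most $u_1$ values of $u_2$. For given $u$, the number of $\gamma'$ with $w(\gamma')\cdot u\le L$ is at most
$$\frac{L^2}{2u_1u_2}\le\frac{L^2}{u_1M}.$$
Summing over $u_2$ and over $u_1<M/K$ gives at most $L^2/K$. The case $u_2\le u_1$ is the same. The last assertion follows by transposition. ∎

## 5. Large values

**5.1.** Throughout this section, $\omega$ is a nonzero integral functional on $V_k$. For coefficients $c(\gamma)$ supported on $\mathcal M_L$, with $|c(\gamma)|\le1$, put
$$S_c(\theta)=\sum_{\gamma\in\mathcal M_L}c(\gamma)\,e\big(\omega(\gamma\theta)\big),\qquad\theta\in\mathbb T .$$
The frequencies $\omega\circ\gamma$ have size $O(|\omega|L^k)$, and $|S_c|\le L^2$.

**5.2. Proposition.** *For every $\varepsilon>0$ there is $\eta\in(0,\frac1{100}]$, depending only on $k$ and $\varepsilon$, with the following property. If $|\omega|\le L^\eta$, then for any coefficients $c$ the set*
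$$\{\theta\in\mathbb T:\ |S_c(\theta)|\ge L^{2-\eta}\}$$
*can be covered by $O(L^\varepsilon)$ balls of radius $L^{-k}$.*

We prepare the proof with three lemmas. A set is called $r$-separated if its points are at mutual distance at least $r$.

**5.3. Lemma.** *For $\zeta\in V_k$ with $|\zeta|\ge1$,*
$$I(\zeta):=\sum_{\gamma\in\mathcal M_L}e\big(L^{-k}\omega(\gamma\zeta)\big)\ll L^2\Big(|\zeta|^{-1/(4k)}+|\omega||\zeta|L^{-1/8}\Big).$$

*Proof.* Let $\|\gamma\|=N$, $u(\gamma)=(x,N-x)$ and $w(\gamma)=(y,N-y)$. The relation $\det\gamma=1$ gives
$$N\gamma=\begin{pmatrix}x\\N-x\end{pmatrix}\begin{pmatrix}y&N-y\end{pmatrix}+\begin{pmatrix}1&-1\\-1&1\end{pmatrix}. \tag{5.1}$$
Thus $xy\equiv-1\pmod N$. As $\gamma$ runs over the matrices of norm $N$, the integer $x$ runs over the reduced residues in $[1,N-1]$.

Put $\sigma=x/N$ and $t=y/N$. By (5.1), $\gamma^{-1}$ differs by $O(1/N)$ from the map
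$$(X,Y)\mapsto N\big((1-\sigma)X-\sigma Y\big)\,(1-t,-t).$$
Hence
$$L^{-k}\omega(\gamma\zeta)=(N/L)^k\,\Phi(\sigma)\Theta(t)+O(|\omega||\zeta|/L),$$
where
$$\Phi(\sigma)=\omega\big(((1-\sigma)X-\sigma Y)^k\big),\qquad\Theta(t)=\zeta(1-t,-t).$$
The maps $\omega\mapsto\Phi$ and $\zeta\mapsto\Theta$ are linear isomorphisms onto the polynomials of degree at most $k$. So the maxima of $|\Phi|$ and $|\Theta|$ on $[0,1]$ are comparable to $|\omega|$ and $|\zeta|$.

We use the following standard consequence of Weil's bound (see [15]). The number of points $(x/N,y/N)$ with $xy\equiv-1\pmod N$ in a rectangle $\mathcal R\subset[0,1]^2$ is
$$\varphi(N)\operatorname{area}(\mathcal R)+O_\varepsilon(N^{1/2+\varepsilon}).$$
We take $\varepsilon=1/8$ and divide $[0,1]^2$ into squares of side about $L^{-1/8}$. The function $\Phi(\sigma)\Theta(t)$ has Lipschitz constant $O(|\omega||\zeta|)$, so
$$I(\zeta)=\int_0^1\!\!\int_0^1\sum_{N\le L}\varphi(N)\,e\big((N/L)^k\Phi(\sigma)\Theta(t)\big)\,d\sigma\,dt+O\big(|\omega||\zeta|L^{2-1/8}\big).$$
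For real $A$, partial summation gives
$$\sum_{N\le L}\varphi(N)\,e\big(A(N/L)^k\big)=\frac{6L^2}{\pi^2}\int_0^1z\,e(Az^k)\,dz+O\big((1+|A|)L\log L\big).$$
By van der Corput's lemma the last integral is $O(\min(1,|A|^{-1/k}))$.

A polynomial of degree at most $k$ is smaller than $\epsilon$ times its maximum modulus on $[0,1]$ only on a set of measure $O(\epsilon^{1/k})$. Take $\epsilon=|\zeta|^{-1/4}$ and recall that $|\omega|\ge1$. Then $|\Phi(\sigma)\Theta(t)|\gg|\zeta|^{1/2}$ outside a set of measure $O(|\zeta|^{-1/(4k)})$. The lemma follows. ∎

**5.4. Lemma.** *Let $0<\tau\le1$, and suppose that $|\omega|$ and $\tau^{-1}$ are at most $L^{1/100}$. Let $E\subset\mathbb T$ be an $L^{-k}$-separated set on which $|S_c|\ge\tau L^2$. If $E$ lies in a ball of radius $L^{-k+1/16}$, then*
$$\#E\ll\tau^{-C},\qquad C=2+8k(k+1).$$

*Proof.* We use the method of Halász and Montgomery [14]. Lift the points of $E$ to $V_k$ in the form $\theta_0+L^{-k}\zeta$, with $|\zeta|\le L^{1/16}$. The $\zeta$ are $1$-separated. Let $D=(C_0\tau^{-2})^{4k}$, where $C_0\geq1$ is a constant to be chosen. Pass to a subset $E'$ whose $\zeta$ are $D$-separated and for which $\#E\ll D^{k+1}\#E'$.

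For suitable numbers $\epsilon_\theta$ of modulus one,
$$\#E'\,\tau L^2\le\sum_{\gamma\in\mathcal M_L}\Big|\sum_{\theta\in E'}\epsilon_\theta\,e\big(\omega(\gamma\theta)\big)\Big|.$$
The Cauchy–Schwarz inequality and Lemma 5.3 give
$$(\#E')^2\tau^2\le L^{-2}\sum_{\zeta,\zeta'}|I(\zeta-\zeta')|\le\#E'+C_1(\#E')^2\Big(\frac{\tau^2}{C_0}+|\omega|L^{-1/16}\Big),$$
with $C_1\geq1$ depending only on $k$. Take $C_0=4C_1$. Since $|\omega|\tau^{-2}\le L^{3/100}$, we have $C_1|\omega|L^{-1/16}\le\tau^2/4$ for large $L$. Hence $\#E'\le2\tau^{-2}$, and the lemma follows. ∎

**5.5.** Keep $\omega$ fixed. Let $\mathcal N(L,\tau)$ be the largest size of an $L^{-k}$-separated subset of $\{|S_c|\ge\tau L^2\}$, the maximum being taken over all coefficients $c$. Each of these level sets is covered by $\mathcal N(L,\tau)$ closed balls of radius $L^{-k}$. Trivially
$$\mathcal N(L,\tau)\ll L^{k(k+1)}. \tag{5.2}$$
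Put $\kappa=1/(40k)$.

**5.6. Lemma.** *Let $0<\tau\le1$, and suppose that $|\omega|$ and $\tau^{-1}$ are at most $L^{\kappa/4}$. Then*
$$\mathcal N(L,\tau)\ll\tau^{-C-3}\,\mathcal N(L',\tau'),\qquad L'=\frac{8L^{1-\kappa}}{\tau},\quad\tau'=\frac{\tau^3}{256}.$$

*Proof.* Let $E$ be an $L^{-k}$-separated set on which $|S_c|\ge\tau L^2$. Apply Lemma 4.2 with $M=L^\kappa$ and $K=8/\tau$. Then $L'=KL/M$ and $\tau'=\tau/(4K^2)$. At most $\tau L^2/2$ matrices fail to factor. Therefore, for $\theta\in E$,
$$\sum_{u(\gamma'')\in\mathcal C(M,K)}|S_{\gamma''}(\gamma''\theta)|\ge\frac{\tau L^2}2,\qquad
S_{\gamma''}(\theta')=\sum_{\gamma'\in\mathcal M_{L'}}c(\gamma'\gamma'')\,e\big(\omega(\gamma'\theta')\big).$$
The sum on the left has at most $M^2$ terms, each at most $L'^2$. The terms smaller than $\tau'L'^2$ contribute at most $\tau L^2/4$. So at least $\tau L^2/(4L'^2)=\tau'M^2$ terms satisfy
$$|S_{\gamma''}(\gamma''\theta)|\ge\tau'L'^2 .$$
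By double counting, a single $\gamma''$ satisfies this inequality for at least $\tau'\#E$ points $\theta\in E$.

The images $\gamma''\theta$ of these points lie in $\mathcal N(L',\tau')$ balls of radius $L'^{-k}$. By 3.2, the preimage of each ball under $\gamma''$ lies in a ball of radius
$$O(M^kL'^{-k})=O(M^{2k}L^{-k})=O(L^{-k+1/20}).$$
By Lemma 5.4, each preimage contains $O(\tau^{-C})$ points of $E$. Thus $\tau'\#E\ll\tau^{-C}\mathcal N(L',\tau')$. ∎

**5.7. Proof of Proposition 5.2.** Choose $J$ with $k(k+1)(1-\kappa/2)^J\le\varepsilon/2$. Then choose $\eta\in(0,\frac1{100}]$ with
$$4^J\eta\le\frac\kappa4(1-\kappa)^J,\qquad(C+3)\,4^J\eta\le\frac\varepsilon2 .$$
Put $L_0=L$ and $\tau_0=L^{-\eta}$, and define
$$L_{j+1}=8L_j^{1-\kappa}/\tau_j,\qquad\tau_{j+1}=\tau_j^3/256 .$$
For large $L$, induction gives $\tau_j\ge L^{-4^j\eta}$ and $L_j\ge L^{(1-\kappa)^j}$. Hence $|\omega|$ and $\tau_j^{-1}$ are at most $L_j^{\kappa/4}$ for all $j\le J$. So Lemma 5.6 applies at each step, and $L_{j+1}\le L_j^{1-\kappa/2}$ for $j<J$. Together with (5.2) this gives
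$$\mathcal N(L,L^{-\eta})\ll L_J^{k(k+1)}\prod_{j<J}\tau_j^{-C-3}\le L^{\varepsilon/2}L^{\varepsilon/2}.\qquad∎$$

## 6. Equidistribution of Bézout forms

**6.1. Theorem.** *There is $\delta_1=\delta_1(k)\in(0,\frac1{100}]$ with the following property. Let $\omega$ be a nonzero integral functional on $V_k$ and $Q$ a positive integer, with $|\omega|,Q\le U^{\delta_1}$. Let $\chi$ be a function on $\mathrm{SL}(2,\mathbb Z/Q\mathbb Z)$ with $|\chi|\le1$. Then, for every convex set $\mathcal D\subset\{x,y>0,\ x+y\le U\}$,*
$$\Sigma:=\sum_{v_0\in\mathcal P\cap\mathcal D}\chi(\gamma_{v_0})\,e\big(\omega(\xi(v_0))/Q\big)\ll U^{2-\delta_1}.$$

**6.2. Proof.**

**6.2.1.** Let $\eta$ be given by Proposition 5.2 with $\varepsilon=1/4$. Put
$$\delta_1=\eta/12,\qquad M=U^{1/4},\qquad L=2M,\qquad K=U^{\delta_1}=M^{\eta/3},\qquad Z=KU/M.$$
Thus $|\omega|,Q\le K\le L^\eta$.

Let $\mathcal G=\{\gamma\in\mathcal M:w(\gamma)\in\mathcal C(M,K)\}$, a subset of $\mathcal M_L$. By Lemma 4.2, the map $(\gamma,v)\mapsto\gamma v$ is injective on $\mathcal G\times\mathcal P$. Moreover, all but $O(U^2/K)$ of the $v_0\in\mathcal P\cap\mathcal D$ are of the form $\gamma v$ with $\gamma\in\mathcal G$ and $|v|\le Z$.

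There are at most $M^2U=U^{3/2}$ pairs $(\gamma,v)$ with $|v|<U^{1/2}$. For the other pairs, Lemma 3.3 gives $\xi(\gamma v)=\gamma\xi(v)+O(U^{-1/2})$. Writing $\theta_v=\xi(v)/Q$, we obtain
$$\Sigma=\sum_{\substack{v\in\mathcal P\\U^{1/2}\le|v|\le Z}}\ \sum_{\gamma\in\mathcal G}1_{\mathcal D}(\gamma v)\,\chi(\gamma\gamma_v)\,e\big(\omega(\gamma\theta_v)\big)+O(U^2/K).$$

**6.2.2.** Cover $[0,Z]^2$ by $O(K^4)$ disjoint half-open squares of side $U/(KM)$. Let $v^*$ be the lower left corner of the square containing $v$. Then $\gamma v$ and $\gamma v^*$ are at distance $O(U/K)$. So $1_{\mathcal D}(\gamma v)=1_{\mathcal D}(\gamma v^*)$ unless $\gamma v$ is within $O(U/K)$ of the boundary of $\mathcal D$.

Since $\mathcal D$ is convex, only $O(U^2/K)$ lattice points are that close to its boundary. By injectivity, we may replace $1_{\mathcal D}(\gamma v)$ by $1_{\mathcal D}(\gamma v^*)$ at a cost of $O(U^2/K)$.

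The inner sum is now $S_c(\theta_v)$, where the coefficients $c$ depend only on $v^*$ and on $\gamma_v$ modulo $Q$. There are $O(K^4Q^4)=O(K^8)$ possibilities for $c$.

**6.2.3.** The vectors $v$ with $|S_c(\theta_v)|<L^{2-\eta}$ contribute
$$O(Z^2L^{2-\eta})=O(K^2M^{-\eta}U^2)=O(U^2/K).$$
For every other $v$, Proposition 5.2 places $\theta_v$ in one of $O(K^8M^{1/4})$ balls of radius $L^{-k}\le1/M$.

We have $M\le Z\le M^4$. So Lemma 3.6, with $\varepsilon=1/16$, shows that each ball contains $\theta_v$ for $O(KZ^2M^{-3/4})$ vectors $v$. Each such $v$ contributes at most $L^2$. Their total contribution is therefore
$$O(K^9M^{-1/2}Z^2L^2)=O(K^{11}M^{-1/2}U^2).$$
This is $O(U^2/K)$, since $K^{12}=M^{4\eta}\le M^{1/2}$. ∎

**6.3. Proof of Theorem 2.2.** Only primitive vectors can be admissible. We may ignore the $O(1)$ primitive vectors that lie on an axis or are zeros of some $G_i$.

Split $\mathcal D$ into its four quadrants, and move each to the positive quadrant by a matrix $\mathrm{diag}(\pm1,\pm1)$. By Lemma 3.4(ii), this changes all the $\omega_{F_i,G_i}$ by the same invertible linear map. The hypothesis is therefore preserved, and it is enough to sum over $v\in\mathcal P\cap\mathcal D$, where $|v|\le2U$.

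Let $H=U^{\delta_2}$, and let $Q$ be the product of the $s$ integers supplied by Lemma 3.4(i). Then
$$\omega=Q\sum_ih_i\,\omega_{F_i,G_i}$$
is integral and nonzero. Both $Q$ and $|\omega|$ are $O(H^{(s+1)(d+1)})$. By Lemma 3.5,
$$\prod_i\psi_{F_i,G_i,h_i}(v)=\chi(\gamma_v)\,e\big(\omega(\xi(v))/Q\big)+O(H^{d+1}/|v|),$$
where $\chi$ is defined modulo $Q$ and $|\chi|\le1$. The error terms sum to $O(H^{d+1}U)$. The theorem follows from Theorem 6.1 with
$$\delta_2=\frac{\delta_1}{2(s+1)(d+1)}.\qquad∎$$

## 7. The main theorem

The proof of Theorem 1.4 needs two more lemmas. The first provides many pairwise independent sublattices with short bases. The second verifies the hypothesis of Theorem 2.2.

**7.1. Lemma.** *Let $P$ be large and $L=17\sqrt P$. There is a set $\mathcal H$ of integer matrices, with entries in $[-L,L]$ and determinants in $(P,2P]$, such that*
$$\mu:=\sum_{\gamma\in\mathcal H}\frac1{\det\gamma}\gg\frac{L^2}{\log L}.$$
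*Moreover, for every integer $U\ge P^6$, the function $r(v_0)=\#\{\gamma\in\mathcal H:v_0\in\gamma\mathbb Z^2\}$ satisfies*
$$\sum_{v_0\in[1,U]^2\cap\mathbb Z^2}(r(v_0)-\mu)^2\ll U^2\mu .$$

*Proof.* Let $p\in(P,2P]$ be prime. There are $p+1$ sublattices of $\mathbb Z^2$ of index $p$. At most $p/2$ nonzero integer vectors have Euclidean length less than $\sqrt p/10$, and each lies in exactly one of these sublattices. So at least $p/2$ of the sublattices contain no such vector.

The lengths in a reduced basis have product at most $2p/\sqrt3$. Each of these sublattices therefore has a basis of vectors of length at most $12\sqrt p\le L$. For each sublattice choose one such basis matrix, of determinant $+p$, and let $\mathcal H$ be the set of all matrices chosen. Chebyshev's bound gives the estimate for $\mu$.

Let $\gamma\ne\gamma'$ in $\mathcal H$ have determinants $p,p'$. Then $\gamma\mathbb Z^2\cap\gamma'\mathbb Z^2$ has index $pp'$, whether or not $p=p'$. Hence
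$$\big(1_{\gamma\mathbb Z^2}-1/p\big)\big(1_{\gamma'\mathbb Z^2}-1/p'\big)$$
has period $pp'$ in each variable and mean zero. Its sum over $[1,U]^2$ is $O(UP^2)$. For $\gamma=\gamma'$ the mean is at most $1/p$. As $\#\mathcal H\ll P^2$, the sum in the lemma is $O(U^2\mu+UP^6)$. ∎

**7.2. Lemma.** *For $\rho_0,\rho_1,\rho_0',\rho_1'\in\mathbb Z^2\cap[-L,L]^2$, let $\gamma_{ij}$ be the matrix with rows $\rho_i$ and $\rho_j'$. Among all such quadruples, the proportion for which every $\gamma_{ij}$ is nonsingular and*
$$\sum_{i,j\in\{0,1\}}(-1)^{i+j}\,\omega_{F\circ\gamma_{ij},\,G\circ\gamma_{ij}}=0$$
*is $O(1/L)$, uniformly in $F$ and $G$.*

*Proof.* Choose $g\in V_k$ with $\omega_{F,G}(g)\ne0$. By Lemma 3.4(ii),
$$\Omega(\gamma):=\omega_{F\circ\gamma,G\circ\gamma}(g)=\frac{\omega_{F,G}(g\circ\operatorname{adj}\gamma)}{(\det\gamma)^{k+1}} .$$
The numerator is a polynomial of degree $k$ in the entries of $\gamma$, and it is nonzero at the identity. The determinant is irreducible and $2(k+1)>k$. So in lowest terms the denominator of $\Omega$ is a positive power of $\det\gamma$.

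The four polynomials $\det\gamma_{ij}$ are irreducible and pairwise nonproportional. Hence the poles cannot cancel, and $\sum(-1)^{i+j}\Omega(\gamma_{ij})$ is a nonzero rational function of eight variables. After clearing denominators we have a nonzero polynomial of degree $O(1)$. Such a polynomial vanishes at a proportion $O(1/L)$ of the integer points of $[-L,L]^8$. ∎

**7.3. Proof of Theorem 1.4.**

**7.3.1.** We may assume that $U$ is an integer. Suppose first that $|\alpha_m|,|\beta_n|\le1$, and extend both sequences by zero outside $[1,U]$. Let $\delta_2=\delta_2(d,4)$. Assume that $|h|$ and the height of $(F,G)$ are at most $U^{\delta_2/4}$. Apply Lemma 7.1 with
$$L=U^{\delta_2/(4d)}.$$

Put $f(m,n)=\alpha_m\beta_n\psi(m,n)$. By Lemma 7.1 and the Cauchy–Schwarz inequality,
$$\mathcal B(\alpha,\beta)=\frac{\mathcal T}\mu+O(U^2\mu^{-1/2}),\qquad\mathcal T=\sum_{\gamma\in\mathcal H}\sum_{v\in\mathbb Z^2}f(\gamma v). \tag{7.1}$$
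For $\gamma\in\mathcal H$, the entries of $\gamma^{-1}$ are $O(1/L)$. So we may restrict $v$ to the set $\mathcal V=\mathbb Z^2\cap[-Z,Z]^2$, for some $Z\asymp U/L$.

**7.3.2.** Let $\mathbb E$ denote an average, with $v$ ranging over $\mathcal V$ and the row vectors over $\mathbb Z^2\cap[-L,L]^2$. For the matrix $\gamma$ with rows $\rho,\rho'$, put
$$\Psi_v(\rho,\rho')=1_{\mathcal H}(\gamma)\,\psi(\gamma v).$$
Then
$$|\mathcal T|\ll L^4Z^2\ \mathbb E_v\big|\mathbb E_{\rho,\rho'}\,\alpha_{\rho\cdot v}\,\beta_{\rho'\cdot v}\,\Psi_v(\rho,\rho')\big| .$$
For fixed $v$, the first coefficient depends only on $\rho$ and the second only on $\rho'$. Two applications of the Cauchy–Schwarz inequality remove them. Hölder's inequality in $v$ then gives
$$\Big(\frac{|\mathcal T|}{L^4Z^2}\Big)^4\ll\mathbb E_{\rho_0,\rho_1,\rho_0',\rho_1'}\Big|\mathbb E_v\,\Psi_v(\rho_0,\rho_0')\,\overline{\Psi_v(\rho_0,\rho_1')}\,\overline{\Psi_v(\rho_1,\rho_0')}\,\Psi_v(\rho_1,\rho_1')\Big|. \tag{7.2}$$

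**7.3.3.** The inner average in (7.2) vanishes unless all four matrices $\gamma_{ij}$ lie in $\mathcal H$. In that case it equals
$$\mathbb E_v\prod_{i,j\in\{0,1\}}\psi_{F\circ\gamma_{ij},\ G\circ\gamma_{ij},\ (-1)^{i+j}h}(v).$$
The four pairs that occur here are coprime. Their heights are $O(U^{\delta_2/4}L^d)=O(U^{\delta_2/2})$, which is at most $Z^{\delta_2}$ for large $U$.

By Lemma 7.2, Theorem 2.2 applies to all but a proportion $O(1/L)$ of the quadruples. Where it applies, it bounds the average by $O(Z^{-\delta_2})=O(1/L)$. For the other quadruples we use the bound $1$.

Thus (7.2) is $O(1/L)$, and $\mathcal T\ll U^2L^{2-1/4}$. By (7.1),
$$\mathcal B(\alpha,\beta)\ll U^2L^{-1/4}\log L\ll U^{2-\delta_3},\qquad\delta_3=\frac{\delta_2}{20d}. \tag{7.3}$$

**7.3.4.** For general sequences, normalize $\|\alpha\|_2=\|\beta\|_2=U^{1/2}$ and put $\delta=\delta_3/3$. Each sequence has $\ell^1$ norm at most $U$. The terms of modulus greater than $U^\delta$ have $\ell^1$ norm at most $U^{1-\delta}$, so they contribute $O(U^{2-\delta})$ to $\mathcal B$. By (7.3), the remaining terms contribute
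$$O(U^{2\delta}U^{2-\delta_3})=O(U^{2-\delta}).$$
This proves the theorem. ∎

**7.4. Proof of Corollary 1.5.** Apply Theorem 1.4 to the indicator functions of $\mathcal A_1$ and $\mathcal A_2$, for $1\le h\le U^\delta$. Then use the Erdős–Turán inequality. ∎

**7.5. Proof of Corollary 1.7.** Only coprime $m,n$ can occur. Write $t+1=m^ar$, so that $m^ar\equiv1\pmod{n^b}$. We have $T+1\le m^an^b$ and $m,n\ge2$. So each pair $(m,n)$ gives at most one $t$, and it gives one exactly when
$$\Big\{\frac{\overline{m^a}}{n^b}\Big\}\le\frac{T+1}{m^an^b}.$$
Divide $(U,2U]^2$ into $J^2$ equal squares, where $J=\lceil U^{\delta/4}\rceil$. On each square the right side varies by $O(1/J)$. Apply Corollary 1.5 on each square, once with the least and once with the greatest value of the right side. The total error is
$$O\big(U^2/J+J^2U^{2-\delta}\log2U\big)=O(U^{2-\delta/4}).$$
Replacing $T+1$ by $T$ in the main term costs $O(1)$. ∎

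## 8. Counterexamples

**8.1.** Theorem 1.4 fails for general coprime polynomials. For $F=XY+1$ and $G=Y$ we have $\psi(m,n)=e(h/n)$. With $h=1$ and $\alpha=\beta=1$ there is no cancellation.

**8.2.** The condition $\sum h_i\omega_{F_i,G_i}\ne0$ in Theorem 2.2 cannot be dropped. It follows from (2.1) that $\omega_{G,F}=-\omega_{F,G}$. Correspondingly,
$$\frac{\overline{m^a}}{n^b}+\frac{\overline{n^b}}{m^a}\equiv\frac1{m^an^b}\pmod1,$$
so the product of these two phases is close to $1$ for almost all coprime pairs $(m,n)$.

**8.3.** The exponent $\delta$ in Theorem 1.4 cannot exceed $1/2$. Take $F=X^a$ and $G=Y^b$. Let $\beta$ be the indicator function of a single prime $q\in(U/2,U]$, and let $\alpha_m=\overline{\psi(m,q)}$. Then $\mathcal B(\alpha,\beta)\asymp U$, while $\|\alpha\|_2\|\beta\|_2\asymp U^{1/2}$.
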